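\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,a4wide}

\title{Hierarchical hyperbolicity of Artin-Tits groups of spherical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
We prove that every Artin-Tits group of spherical type is hierarchically hyperbolic, the hierarchy being that of its parabolic subgroups. In particular, the Masur-Minsky distance formula holds in these groups, including types $E_6$, $E_7$ and $E_8$.
\end{abstract}

\maketitle

\section{Introduction}
Much of the large-scale geometry of braid groups comes from the work of Masur and Minsky on curves and subsurfaces \cite{MM1,MM2}. This work also has algorithmic uses: the quadratic Nielsen-Thurston classification of braids in \cite{Calvez} combines Garside theory with their linear bound on conjugators. Garside theory is available in every Artin-Tits group of spherical type, but in general there is no surface. The problem is therefore to rebuild the Masur-Minsky theory without one. That theory has been axiomatized under the name of \emph{hierarchical hyperbolicity} \cite{BHS1,BHS2}, and Calvez and Wiest \cite{CW3} set the goal of proving that these groups are hierarchically hyperbolic, with parabolic subgroups in the role of curves.

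Two methods have been used so far. Surfaces settle types $A_n$ and $B_n$, and the dihedral types are elementary. However, the groups of type $E_6$, $E_7$, $E_8$ have no geometric embedding in a mapping class group \cite{Wajnryb}.

Garside theory applies to all types. It yields one hyperbolic space with an interesting action \cite{CW1,CW2}, and an algebraic substitute for the curve complex \cite{CGGW}. To our knowledge it has not produced subsurface projections or twisting numbers, which are the heart of the theory.

We construct these from complex differential geometry, using the cone metrics of Couwenberg, Heckman and Looijenga \cite{CHL}. The proof does not use the classification of Coxeter groups. Its constants come from compactness arguments and are not explicit.

\begin{thm}\label{main}
Every Artin-Tits group $A$ of spherical type is a hierarchically hyperbolic group. If $A$ is irreducible, so is $A/Z(A)$. Each unbounded hyperbolic space in the structure of $A/Z(A)$ is quasi-isometric either to a line, measuring the twisting about an irreducible parabolic subgroup, or to one of the graphs of irreducible parabolic subgroups $\mathcal C(U)$ of Definition \ref{domain}.
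\end{thm}

\begin{cor}\label{cor}
Let $A$ be irreducible of spherical type and of rank $n\geqslant3$.
\begin{itemize}
\item[(1)] The word metric of $A/Z(A)$ satisfies the distance formula: up to multiplicative and additive constants, it is the sum of those distances between projections to the above spaces which exceed a given large threshold.
\item[(2)] The graph of irreducible parabolic subgroups is hyperbolic and $A/Z(A)$ acts on it acylindrically.
\item[(3)] There is $K$ such that any two conjugate elements $x,y\in A$ acting loxodromically on this graph are conjugate by an element of length at most $K(|x|+|y|)$.
\item[(4)] Every $(n-1)$-dimensional quasiflat in $A/Z(A)$ is at finite Hausdorff distance from a finite union of standard orthants, in the sense of \cite{BHS3}.
\end{itemize}
\end{cor}

Section \ref{S:2} recalls the tools, states the two main intermediate results (Theorems \ref{space} and \ref{proj}) and describes the structure. Section \ref{S:3} contains the proofs.

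\section{Hierarchies and parabolic subgroups}\label{S:2}
\subsection{Reminders on parabolic subgroups}
Unless otherwise stated, $A$ is irreducible of spherical type, with standard generating set $S$, rank $n=|S|\geqslant2$, Coxeter group $W$ and Garside element $\Delta$. A \emph{parabolic subgroup} is a conjugate of a subgroup $A_X=\langle X\rangle$ with $X\subseteq S$. It is the direct product of its irreducible \emph{components}. A \emph{curve} is a non-trivial proper irreducible parabolic subgroup $c$. Its \emph{twist} $z_c$ is the corresponding conjugate of $\Delta_X^2$. Two curves are \emph{compatible} if their twists commute; otherwise they \emph{cross}.

\begin{defi}
A \emph{marking} of a parabolic subgroup $P$ is a generating set of $P$ of the form $gXg^{-1}$ with $X\subseteq S$. A parabolic subgroup $Q\subseteq P$ is \emph{standard} for a marking $\mu$ if it is generated by $\mu|_Q=\mu\cap Q$.
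\end{defi}

We write $M(P)$ for the set of markings of $P$, $M=M(A)$, and $M_Q\subseteq M$ for the set of markings for which $Q$ is standard. We abbreviate $a\mu a^{-1}$ to $a\mu$.

Let $G$ be the group generated by the inner and the diagram automorphisms of $A$. It contains $A/Z(A)$ with finite index, and proper parabolic subgroups embed in it. Join $\mu$ to $s^{\pm1}\mu$ for $s\in\mu$. Then $M$ is a connected, locally finite graph. The stabilizer of $S$ in $A$ is $\langle\Delta\rangle$ \cite{BS}, so $G$ acts on $M$ transitively with finite stabilizers.

\begin{thm}\label{facts}\cite{CGGW,Godelle,Paris}
\begin{itemize}
\item[(1)] Parabolic subgroups are closed under intersection and contain the roots of their elements. A parabolic subgroup contained in $P$ is a parabolic subgroup of $P$.
\item[(2)] Two curves are compatible if and only if some non-zero powers of their twists commute, if and only if they are nested or they commute elementwise and intersect trivially. The normalizer of $c$ is the centralizer of $z_c$.
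\item[(3)] Any two elements of $M_Q$ are related by moves $\mu\mapsto a\mu$, where either $a\in Q$, or $a^{\pm1}$ is the Garside element of a subset of $\mu$ consisting of $\mu|_Q$ and one more generator.
\end{itemize}
\end{thm}

Thus there is a smallest parabolic subgroup $P\vee Q$ containing $P$ and $Q$. It is irreducible if $P,Q$ are curves which cross or which contain a common curve. If $Q\subseteq P$, every $P$-orbit in $M_P$ meets $M_Q$. By (3), $P$ is transitive on $M(P)$, so the normalizer of $P$ acts on $P$ by inner and diagram automorphisms. Hence any $G$-equivariant construction can be applied unambiguously to a curve in place of $A$.

A \emph{multicurve} is a set of pairwise compatible curves. Multicurves are the simplices of a flag complex. Those which are standard for a given marking form an $(n-2)$-sphere \cite{CD}.

\subsection{Previous works}
We use a criterion of Behrstock, Hagen, Martin and Sisto. Let $\mathcal X$ be a flag complex and $\mathcal W$ a graph whose vertices are the maximal simplices of $\mathcal X$. Let $\mathcal X^+$ be the 1-skeleton of $\mathcal X$, with additional edges between any two vertices lying in $\mathcal W$-adjacent simplices. For a non-maximal (possibly empty) simplex $\Sigma$, let $\Lk^+\Sigma$ be the subgraph of $\mathcal X^+$ induced on its link. Let $\mathcal X_\Sigma^+$ be obtained from $\mathcal X^+$ by deleting the vertices of all simplices having the same link as $\Sigma$.

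\begin{thm}\label{criterion}{\rm(\cite{BHMS}, Theorem 1.18 and Remark 1.19).}
Suppose that for some $\delta$:
\begin{itemize}
\item[(C1)] strictly increasing chains of links have bounded length;
\item[(C2)] each $\Lk^+\Sigma$ is $\delta$-hyperbolic and $(\delta,\delta)$-quasi-isometrically embedded in $\mathcal X^+_\Sigma$;
\item[(C3)] for all $\Sigma_1,\Sigma_2$ there is $\Sigma'\supseteq\Sigma_1$ such that $\Lk\Sigma'$ lies in $\Lk\Sigma_2$ and contains every link $\Lk\Sigma\subseteq\Lk\Sigma_1\cap\Lk\Sigma_2$ for which $\Lk^+\Sigma$ has diameter at least $\delta$;
\item[(C4)] if two distinct non-adjacent vertices of $\Lk\Sigma$ lie in $\mathcal W$-adjacent simplices, then they lie in $\mathcal W$-adjacent simplices containing $\Sigma$.
\end{itemize}
Then $\mathcal W$ is a hierarchically hyperbolic space, with hyperbolic spaces $\Lk^+\Sigma$, two links being orthogonal when they span a join. A group which acts on $\mathcal X$ with finitely many orbits of links, inducing a metrically proper cobounded action on $\mathcal W$, is hierarchically hyperbolic.
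\end{thm}

This criterion was applied to Artin-Tits groups of extra-large type in \cite{HMS}.

Next, let $V$ be the complexified reflection representation of $W$ and $V^\circ$ the complement of the mirrors, so that $A=\pi_1(V^\circ/W)$. For a mirror $H=\ker\alpha_H$, let $\pr_H$ be the orthogonal projection onto $H^\perp$. Then $\sum_H\pr_H=m\,\mathrm{Id}$, where $2m$ is the Coxeter number. The \emph{Dunkl connection} with parameter $\kappa$ is
$$\nabla=d-\kappa\Omega,\qquad \Omega=\sum_H\frac{d\alpha_H}{\alpha_H}\otimes\pr_H.$$
Put $s=1-m\kappa$. The Euler field $E$ satisfies $\Omega(v)E=mv$, hence $\nabla E=s\,\mathrm{Id}$.

\begin{thm}\label{chl}{\rm(\cite{CHL}, Sections 2 and 3).}
The connection $\nabla$ is flat and torsion-free. There is a family of $W$-invariant parallel Hermitian forms $h=h_\kappa$ on $V^\circ$, real-analytic for $\kappa$ near $[0,1/m]$. The form $h$ is positive definite for $0\leqslant\kappa<1/m$, and positive semidefinite with kernel $\mathbb CE$ for $\kappa=1/m$.
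\end{thm}

In rank one we have $m=1$ and we take $h=|z|^{-2\kappa}|dz|^2$.

We refer to \cite{BH} for CAT$(k)$ spaces, and we need two further results. The first extends work of Bowditch \cite{Bowditch}.

\begin{thm}\label{akp}{\rm(\cite{AKP}, lifting globalization and generalized Hadamard-Cartan theorems).}
Let $L$ be a complete, locally CAT$(1)$ length space.
\begin{itemize}
\item[(1)] For each $p\in L$ there is a locally distance-preserving map from a pointed complete CAT$(1)$ space to $(L,p)$, along which every path of length less than $\pi/2$ starting at $p$ lifts uniquely.
\item[(2)] If every loop of length less than $2\pi$ contracts through such loops, then $L$ is CAT$(1)$.
\end{itemize}
\end{thm}

The second is that a hyperbolic graph remains hyperbolic when a family of uniformly quasiconvex subsets is coned off \cite{KR}.

\subsection{Our construction}
We first build a space on which parabolic subgroups fix convex sets.

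\begin{thm}\label{space}
The group $G$ acts with compact quotient on a complete CAT$(-1)$ space $Y=Y(A)$. There is an equivariant map $p\mapsto P_p$ from $Y$ onto the set of proper parabolic subgroups, with the following properties. Call $p$ \emph{regular} if $P_p=1$.
\begin{itemize}
\item[(1)] $P_p$ has finite index in the stabilizer of $p$. A small enough ball about $p$ contains only points $p'$ with $P_{p'}\subseteq P_p$, and meets each $G$-orbit in finitely many $P_p$-orbits.
\item[(2)] There is an equivariant map $\mu\mapsto y_\mu$ from $M$ to the regular points. Every point is joined to $y_S$ by a rectifiable path whose other points are regular.
\end{itemize}
Moreover, $A$ has a $G$-invariant homogeneous quasimorphism $q_A$ which vanishes on proper parabolic subgroups and satisfies $q_A(\Delta^2)=1$.
\end{thm}

This gives $Y(c)$ and $q_c$ for every curve $c$ of rank at least two. In rank one, $q_c$ is the homomorphism with $q_c(z_c)=1$, and all statements about $Y(c)$ and $\pi_c$ are to be omitted.

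The next result is the core of the paper. The word ``bounded'' and the sign $\approx$ refer to constants depending only on $A$. A \emph{quasi-cocycle} is an antisymmetric real function $t$ with $t(\mu,\mu')+t(\mu',\mu'')\approx t(\mu,\mu'')$.

\begin{thm}\label{proj}
One can assign equivariantly to each curve $c$ a map $\pi_c$ from $M$ to non-empty bounded subsets of $Y(c)$, and a quasi-cocycle $t_c$ on $M$, so that the following hold.
\begin{itemize}
\item[(a)] On each of the following sets, $\pi_c$ has bounded image and $t_c$ is bounded: a pair of adjacent markings; an orbit $Q\mu$ with $\mu\in M_Q$ and $c\not\subseteq Q$; the set $M_d$, for a curve $d$ crossing $c$.
\item[(b)] If $R\supsetneq c$ is a curve and $\mu,\mu'\in M_R$, then $\pi_c(\mu)\approx\pi_c(\mu|_R)$ and $t_c(\mu,\mu')\approx t_c(\mu|_R,\mu'|_R)$, the right-hand sides being computed in $R$.
\item[(c)] If $\mu\in M_c$, then $\pi_c(\mu)\approx y_{\mu|_c}$ and $t_c(\mu,a\mu)\approx q_c(a)$ for all $a\in c$.
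\end{itemize}
\end{thm}

A \emph{flip pair} is a pair of crossing curves which are standard for a common marking and lie in the link of some multicurve with $n-2$ elements. Subsurfaces are replaced by the following notion.

\begin{defi}\label{domain}
Let $R$ be a curve or $A$, and let $Q\subset R$ be parabolic of corank at least two in $R$. The \emph{domain} $U=U(Q,R)$ is the set of curves $c\subsetneq R$ with $c\not\subseteq Q$ which are compatible with the components of $Q$. The graph $\mathcal C(U)$ has vertex set $U$; its edges are the compatible pairs and the flip pairs.
\end{defi}

We can now describe the structure. It follows the blow-up construction of \cite{BHMS,HMS}, and its moves imitate those of \cite{MM2}. Fix a large constant $D$.
\begin{itemize}
\item[1.] Over each curve $c$, the complex $\mathcal X$ has an \emph{apex} $c$, joined to \emph{leaves} $(c,\mu)$, $\mu\in M$. Any two vertices over distinct compatible curves are joined. A maximal simplex is thus a maximal multicurve $\sigma$ with a label $\mu_c\in M$ for each $c\in\sigma$.
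\item[2.] A \emph{twist edge} of $\mathcal W$ replaces one label $\mu_c$ by $\mu'_c$, where $|t_c(\mu_c,\mu'_c)|\leqslant D$.
\item[3.] A \emph{flip edge} of $\mathcal W$ replaces one labelled curve $(c,\mu)$ by $(c',\mu)$, where $c\neq c'$ are both standard for $\mu$.
\end{itemize}
We shall show that $(\mathcal X,\mathcal W)$ satisfies the hypotheses of Theorem \ref{criterion}.

\section{Proofs of our results}\label{S:3}
\subsection{The Dunkl metrics}
For $s\neq0$ put $x=E/s$ and $\Phi=h(x,x)$. Since $\nabla x=\mathrm{Id}$, for $s>0$ the metric $h$ is a flat cone with radius function $\sqrt\Phi$. A dot denotes differentiation in $\kappa$.

Let $p\in V\setminus\{0\}$. Decompose its stabilizer into irreducible factors, $W_p=W_1\times\dots\times W_r$, and write accordingly $V=V_0\oplus V_1\oplus\dots\oplus V_r$, where $V_0$ is the fixed space. An index $i\geqslant1$ marks the objects attached to $(W_i,V_i)$. Define $\Omega_p$ and $\nabla^p$ by keeping only the mirrors through $p$. The operator $\Pi=\sum_{H\ni p}\pr_H$ is $0$ on $V_0$ and $m_i$ on $V_i$. We have $m_i<m$, since equality would make $V_i$ orthogonal to all roots outside $V_i$. In particular $m>1$.

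Versions of the next lemma appear in \cite{CHL,dBP}. We prove it because we need the dependence on $\kappa$.

\begin{lem}\label{linear}
Let $\kappa$ range over a compact interval on which $0\leqslant\kappa m_i<1$ for all $i$. Near $p$ there are $W_p$-equivariant holomorphic coordinates $(y_0,\dots,y_r)$, tangent to $z-p$ and analytic in $\kappa$, in which $\nabla$ becomes $\nabla^p$.
\end{lem}
\begin{proof}
Write $y=z-p$, and use the same letter for the radial vector field at $p$. The operators $k-\kappa\,\mathrm{ad}\,\Pi$, $k\geqslant1$, have inverses of norm $O(1/k)$. Solving degree by degree, we get a unique convergent gauge transformation $\Gamma=1+O(y)$ after which the connection form has constant radial component $-\kappa\Pi$. By flatness, the part of degree $k\geqslant1$ of the new connection form is killed by $k-\kappa\,\mathrm{ad}\,\Pi$, so it vanishes. Thus $\Gamma\nabla=\nabla^p\Gamma$.

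As $\nabla$ is torsion-free, the form $\Gamma\,dy$ is $\nabla^p$-closed, and so are its homogeneous parts $\Gamma_{k-1}dy$. Cartan's formula gives $\nabla^p(\Gamma_{k-1}y)=(k-\kappa\Pi)\Gamma_{k-1}dy$. Hence
$$\xi=\Gamma^{-1}\sum_{k\geqslant1}(1-\kappa\Pi)(k-\kappa\Pi)^{-1}\Gamma_{k-1}y=y+O(y^2)$$
is an equivariant vector field such that $\nabla\xi=\Gamma^{-1}(1-\kappa\Pi)\Gamma$ is parallel. Its flow $\phi_t$ preserves the mirrors and $\nabla$. The maps $e^t\phi_{-t}$ converge as $t\to\infty$, since their $t$-derivative is $O(e^{-t})$. They carry $\nabla$ to its dilates, which converge to $\nabla^p$. The limit is the required chart.
\end{proof}

For $0\leqslant\kappa<1/m$, the monodromy representation of $A$ is irreducible and non-trivial. Indeed, a standard generator has eigenvalues $1$ and $e^{i\pi(1-\kappa)}\neq1$. So a $W$-invariant parallel endomorphism is block diagonal and constant in the chart at a generic point of a mirror. By Hartogs' theorem it extends to $V$. Being homogeneous of degree $0$, it is constant, hence scalar.

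Applying this to the $W_i$ and using Schur's lemma, we find that in the chart at $p$
\begin{equation}\label{local}
h=h^0\oplus\bigoplus_{i\geqslant1}a_ih_i,\qquad E=p+s\Big(y_0+\sum_{i\geqslant1}x_i\Big).
\end{equation}
Here $h^0$ is a constant form on $V_0$, and $a_i>0$ for $\kappa\leqslant1/m$. The second formula holds because the difference of its two sides is parallel and invariant, hence a constant vector in $V_0$.

By Theorem \ref{chl}, the form $\beta=h(\cdot,E)/s$ and the function $\psi=\beta(E)=s\Phi$ are analytic across $s=0$. With $\ell=h^0(\cdot,p)/s$ we have
\begin{equation}\label{beta}
\beta=\ell+h^0(\cdot,y_0)+\sum a_ih_i(\cdot,x_i),\qquad
\psi=\ell(p)+s\Big(2\re\ell(y_0)+h^0(y_0,y_0)+\sum a_i\Phi_i\Big).
\end{equation}
By induction on the rank, $\psi$ is continuous on $V\setminus\{0\}$, and it is positive if $s>0$. At $s=0$ it is a constant, and this constant is positive too. Otherwise $\partial_s\psi$, which is a potential for $h$, would descend to a plurisubharmonic function on $\mathbb P(V)$, and $h$ would vanish.

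\begin{lem}\label{fields}
Let $0\leqslant\kappa<1/m$, rank one being allowed. Every $W$-equivariant holomorphic vector field $\zeta$ on $\{|z|<2\}$ satisfies $h(\zeta,\zeta)\leqslant K\Phi\sup|\zeta|^2$ on $\{|z|\leqslant1\}\cap V^\circ$, with $K$ locally uniform in $\kappa$.
\end{lem}
\begin{proof}
Since $\zeta(0)=0$, the Schwarz lemma and homogeneity reduce the claim to $|z|=1$. Cover this sphere by finitely many charts, and apply (\ref{local}) and induction to the components of $\zeta$.
\end{proof}

The following inequality will show that the cones shrink as $\kappa$ grows.

\begin{prop}\label{ineq}
For $0\leqslant\kappa<1/m$, every tangent vector $v$ satisfies $|h(\Omega(v)v,x)|\leqslant\frac ms\,h(v,v)$.
\end{prop}
\begin{proof}
By continuity, we may assume that $\kappa>0$ and that the line $z+tv$ meets the mirrors at distinct points $t_H\in\mathbb C$. On this line put $f=h(v,v)=\Phi_{t\bar t}$. We have $\Phi_{tt}=-\kappa h(\Omega(v)v,x)$, so we must show that $|\Phi_{tt}|\leqslant\frac{1-s}{s}f$. Near $t_H$, $\Phi$ has the form $f_0+|t-t_H|^{2-2\kappa}f_1$ with $f_0,f_1$ smooth. Near infinity it equals $|t|^{2s}\Phi(v+z/t)$.

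We claim that at every point $w$ other than the $t_H$,
$$u(w):=\lim_{\varepsilon\to0}\int_{|t-w|>\varepsilon}\frac{f(w)-f(t)}{|t-w|^{2+2s}}\,d^2t\ \geqslant0.$$
This is an instance of the Hodge-Riemann relations. Take $w=0$. Consider forms on $\mathbb C\setminus\{0,t_H\}$ with values in the flat unitary bundle $(V,\nabla,h)$, twisted by the monodromy of $t^{-s}$.

There is no non-zero holomorphic $L^2$ form $\omega(t)t^{-s}dt$. Indeed, $h$ dominates a multiple of the Euclidean metric near each $t_H$, and $|t|^{2s-2}$ times such a multiple near infinity. So $\omega$ is entire and $\int_{|t|>1}|\omega|^2|t|^{-2}d^2t<\infty$, which forces $\omega=0$.

The closed form $\eta=v\,t^{-1-s}dt$ is $L^2$ away from $0$. Near $0$, write $v=\sum v_kt^k$ in a flat frame. Then $\eta=d\Psi$, where $\Psi=\sum v_kt^{k-s}/(k-s)$. For a cutoff function $\chi$ at $0$, the form $\eta_1=\eta-d(\chi\Psi)$ is closed and $L^2$. Consider the continuous quadratic form
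$$I(a)=\int i\,h(a\wedge a)=\|a^{1,0}\|^2-\|a^{0,1}\|^2.$$
On closed $L^2$ forms, it is unchanged by adding the differential of a compactly supported section. So $I(\eta_1)=I(\eta_2)$, where $\eta_2$ is the component of $\eta_1$ orthogonal to these differentials. The form $\eta_2$ is closed and coclosed, so $\eta_2^{1,0}$ is holomorphic and vanishes. Hence $I(\eta_1)\leqslant0$. On the other hand, Stokes' formula gives
$$I(\eta_1)=2\int_{|t|>\varepsilon}f\,|t|^{-2-2s}d^2t-\frac{2\pi}{s}f(0)\,\varepsilon^{-2s}+O(\varepsilon^{2-2s}),$$
that is, $I(\eta_1)=-2u(0)$. This proves the claim.

The truncated integrals defining $u$ are $O(|w-t_H|^{-2\kappa-2s})$ near $t_H$ and $O(|w|^{-2})$ near infinity, uniformly in $\varepsilon$. As $\kappa+s<1$, we have $u\in L^a$ for $a>1$ close to $1$. By dominated convergence, $u$ is a positive multiple of the distributional $s$-th power of the positive Laplacian applied to $f$. Both $f$ and $\Phi_{tt}$ lie in $L^b$, where $1/b=1/a-s$. By the Hardy-Littlewood-Sobolev inequality, so do the right-hand sides of
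$$f=K\,|t|^{2s-2}*u,\qquad \Phi_{tt}=\frac{s-1}{s}\,K\Big(\frac{\bar t}{t}\,|t|^{2s-2}\Big)*u.$$
For a suitable $K>0$, the difference of the two sides of the first equation has Fourier transform supported at $0$, so it vanishes. The difference in the second equation is then holomorphic, so it vanishes too. Since $u\geqslant0$, the inequality follows.
\end{proof}

Let $N=V^\circ/\mathbb R_{>0}$, and let $g_\kappa$ be the metric obtained by identifying $N$ with $\{\Phi=1\}$.

\begin{prop}\label{flow}
There is a smooth isotopy $\phi_\kappa$ of $N$, for $0\leqslant\kappa\leqslant1/m$, such that for $\kappa<1/m$
$$-\frac{2m}{s}\,\phi_\kappa^*g_\kappa\leqslant\partial_\kappa(\phi_\kappa^*g_\kappa)\leqslant0.$$
\end{prop}
\begin{proof}
We use Moser's trick. As $\psi>0$, the form $h$ is positive definite on $\ker\beta$ for all $\kappa\in[0,1/m]$. Define a vector field $F\in\ker\beta$ by $h(v,F)=-\frac12\dot\beta(v)$ for $v\in\ker\beta$. It commutes with dilations, so it descends to $N$. We take for $\phi_\kappa$ its flow.

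For $s>0$ write $\dot h=h(\Lambda\cdot,\cdot)$. Then $F$ differs from $F_1=-\frac12\Lambda x-\frac msx$ by a real multiple of $x$, and $(\partial_\kappa+F_1)\Phi=0$. Differentiating $\nabla h=0$ gives $\nabla_v\Lambda=-\Omega(v)-\Omega(v)^*$. The derivative of the metric along the flow is therefore
$$\dot h(v,v)+2\re h(\nabla_vF_1,v)=-\frac ms\,h(v,v)+\re h(\Omega(v)v,x).$$
Proposition \ref{ineq} yields both inequalities.

It remains to see that the flow is complete. Suppose that a trajectory leaves every compact subset of $N$ as $\kappa$ tends to $\kappa_1$ from either side. Among its limit points in the unit sphere, choose $p$ with $\dim V_0$ minimal. The set $J$ of limit points in $V_0$ is compact, and all its points have stabilizer $W_p$.

Near $J$ let $E'=\sum_{i\geqslant1}s_ix_i$. This does not depend on the chart: for $s\neq0$, $x_i$ is the component of $x$ in the subbundle moved by the local monodromy of $W_i$. The function $\varrho=\beta(E')/\psi=\sum a_is_i\Phi_i/\psi$ is continuous, invariant under dilations, and vanishes exactly on $V_0$. We have $F\psi=0$ and, since $E'-\varrho E\in\ker\beta$,
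$$F\big(\beta(E')\big)=2\re h(E',F)=-\re\dot\beta(E')+\varrho\,\dot\psi.$$
Hence $(\partial_\kappa+F)\varrho=\re\beta(\dot E')/\psi$.

The field $\dot E'$ is holomorphic, equivariant and zero on $V_0$. Its $V_0$-component is $W_p$-invariant, so it is $O(\sum_{i\geqslant1}|y_i|^2)=O(\varrho)$. Lemma \ref{fields} applies to the other components. By (\ref{beta}), $(\partial_\kappa+F)\varrho=O(\varrho)$ on a compact neighbourhood of $J$. No limit point on the boundary of this neighbourhood lies in $V_0$. So, for $\kappa$ near $\kappa_1$, $\varrho$ is bounded away from zero whenever the trajectory enters the neighbourhood. By Gronwall's lemma it stays so inside. This contradicts $p\in J$.
\end{proof}

\subsection{Curvature bounds}
For $\kappa=0$, the next statement was conjectured by Allcock \cite{Allcock} and proved in rank two by Panov and Petrunin \cite{PP}. We need it for $\kappa>0$.

\begin{prop}\label{cat0}
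For $0\leqslant\kappa<1/m$, the completion $\widehat V$ of the universal cover of $(V^\circ,h)$ is CAT$(0)$.
\end{prop}
\begin{proof}
The space $\widehat V$ is the Euclidean cone over the completion $L_\kappa$ of $(\widetilde N,g_\kappa)$, so we must show that $L_\kappa$ is CAT$(1)$. In rank one it is a line, and we argue by induction.

The local fundamental group at $p$ injects into $\pi_1(V^\circ)$, because forgetting the other mirrors gives a retraction. By (\ref{local}), each component of the preimage of a small neighbourhood of $p$ therefore completes to a neighbourhood of $p/s$ in the CAT$(0)$ cone $V_0\times\prod\widehat V_i$, with the same radius function. Every Cauchy sequence in $\widetilde N$ eventually lies in such a component, since its projection has a limit point $p\neq0$. So $L_\kappa$ is locally CAT$(1)$.

Call a loop \emph{$r$-coned} if its points are the endpoints of a continuous family of paths of length at most $r$ with a common origin. Suppose that a loop of length at most $l<2\pi$ is $r$-coned for some $r<\pi/2$. By Theorem \ref{akp}(1) it lifts to a loop in a CAT$(1)$ space, where it lies in a ball of radius $l/4$. Hence it is $l/4$-coned, and it contracts through loops of length at most $l$.

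Identify the spaces $L_\kappa$ by Proposition \ref{flow}. Their metrics are non-increasing in $\kappa$, and vary continuously in the bi-Lipschitz sense. Let $\gamma\subset\widetilde N$ be a smooth loop of length $l<2\pi$ at time $\kappa_0$. It has length at most $l$ at all later times, and it bounds a smooth disc in $\widetilde N$. The isotopy is smooth up to $\kappa=1/m$, while $g_\kappa\leqslant sh/\psi$ tends to zero on compact sets. So $\gamma$ is $l/4$-coned at some time $\kappa_1\in[\kappa_0,1/m)$.

Go back from $\kappa_1$ to $\kappa_0$ in finitely many steps, each multiplying lengths by a factor less than $2\pi/l$. By the observation on coned loops, $\gamma$ is again $l/4$-coned after each step. An arbitrary loop of length less than $l$ is a uniform limit of smooth loops of length at most $l$, so it is $r$-coned for some $r<\pi/2$. Theorem \ref{akp}(2) concludes.
\end{proof}

{\it Proof of Theorem \ref{space}.}
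Fix $\kappa$ slightly larger than $1/m$. Then $\psi>0$ on $V\setminus\{0\}$, and $h$ has signature $(n-1,1)$ with $x$ negative. In (\ref{local}) the vector $p$ is negative, so the $a_i$ are positive. Thus $\mathbb P(V^\circ)$ carries a complex hyperbolic metric. Let $Y$ be the completion of its universal cover.

By (\ref{local}), $Y$ is modelled near a point over $[p]$ on a neighbourhood of the apex in the CAT$(0)$ cone $C=\mathbb C^k\times\prod\widehat V_i$, where $k=\dim V_0-1$. The metric has K\"ahler potential $-\log(1-|y|^2)$, where $|y|$ now denotes the distance to the apex. We show that this model is CAT$(-1)$.

Multiplication by $e^{i\theta}$ in flat coordinates is an isometric action of $\mathbb R$ on $C$, which moves each point by an angle at most $|\theta|$. Put $\langle y,y'\rangle=\frac12(|y|^2+|y'|^2-d_C(y,y')^2)$. In each variable this is positively homogeneous, and it is concave because $C$ is a CAT$(0)$ cone. For $|y|,|y'|\leqslant1/3$, define $\rho(y,y')$ by
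$$\cosh\rho(y,y')=\max_{|\theta|\leqslant\pi}\frac{\cos\theta-\langle e^{i\theta}y,y'\rangle}{\sqrt{(1-|y|^2)(1-|y'|^2)}}.$$
Write $d=d_C(y,y')$ and $\lambda=2\sin(|\theta|/2)$. Then $\cos\theta=1-\lambda^2/2$ and $d_C(e^{i\theta}y,y')\leqslant d+\lambda|y|$. Comparing with $\theta=0$, a maximizing angle satisfies $\lambda\leqslant2d|y|/(1-|y|^2)$, so that $|\theta|<\pi/4$. The same estimate gives $\cosh\rho\geqslant1+d^2/2$, and $\rho/d\to1$ as $y,y'$ tend to the apex.

Let $|y|,|y'|\leqslant1/4$, $l=\rho(y,y')$, and let $\theta$ be maximizing. In $\mathbb C\times C$, join $e^{i\theta}(1,y)$ to $(1,y')$ by a geodesic. Rescale its points $(w,y)$ onto the quadric $|w|^2-|y|^2=1$. Parametrize the resulting hyperbola by arc length $t\in[0,l]$, and write its points as positive multiples of $e^{i\theta(t)}(1,y(t))$. Then $\theta(t)$ lies between $0$ and $\theta$, and $|y(t)|\leqslant1/3$. Apply concavity and homogeneity at the maximizing angle for $y(t)$ and any $y''$ with $|y''|\leqslant1/3$. We get
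$$\sinh l\,\cosh\rho(y(t),y'')\leqslant\sinh(l-t)\cosh\rho(y,y'')+\sinh t\,\cosh\rho(y',y'').$$
This implies the triangle inequality: if $\rho(y,y'')<t$ and $\rho(y',y'')<l-t$, the right-hand side is less than $\sinh l$. Taking for $y''$ the apex gives $|y(t)|\leqslant1/4$. Taking $y''=y$, $y'$ and $y(t')$ in turn shows that $y(t)$ is a $\rho$-geodesic. The displayed inequality is then the CAT$(-1)$ comparison.

For nearby points, $2\cosh\rho-2$ is the maximum, over small rotations, of the squared pseudo-Euclidean distance between their lifts to the quadric. It is therefore independent of the chart. At the centre of a chart, both $\rho$ and the metric of $Y$ are asymptotic to $d_C$. Every point is such a centre and both are length metrics, so they agree locally. Hence $Y$ is locally CAT$(-1)$. Every loop can be pushed into the regular part, which is simply connected. By the Cartan-Hadamard theorem, $Y$ is CAT$(-1)$.

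The group $A$ and the diagram automorphisms act on $Y$. The element $\Delta$ acts as the diagram automorphism that it induces, since on $V$ the two differ by a half-turn. So $G$ acts, and the quotient is a finite quotient of $\mathbb P(V)$. We take for $P_p$ the local fundamental group of $V^\circ/W$. At a point of a face of type $X$ of the fundamental chamber it is $A_X$, and by connectedness of the strata it is always parabolic. We take for $y_S$ the centre of the chamber. Properties (1) and (2) can be read off the local models.

Finally, develop points $z,z'$ of the universal cover of $V^\circ$ to negative vectors $x,x'$. Let $\theta(z,z')$ be the continuous argument of $-h(x,x')$ which vanishes on the diagonal. Its coboundary is Cartan's angular invariant, which is at most $\pi/2$ in absolute value. So $a\mapsto\theta(az,z)$ is a quasimorphism. It is bounded on $P_p$, as one sees by taking $z$ near $p$, and it equals $2\pi sk$ on $\Delta^{2k}$. Its normalized homogenization is $q_A$.\hfill$\Box$

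\subsection{Projections and twisting numbers}
Suppose that an element $a$ of a proper parabolic subgroup fixes $p\in Y$. Some power of $a$ equals $b\Delta^{2k}$ with $b\in P_p$. Applying $q_A$ gives $k=0$, so $a\in P_p$. Thus the fixed set of a proper parabolic subgroup $P$ is
$$Y_P=\{p\ |\ P\subseteq P_p\}.$$
It is non-empty, closed and convex. We have $Y_P\cap Y_Q=Y_{P\vee Q}$, where $Y_A=\emptyset$. If $z_c$ fixes $p$ then $c\subseteq P_p$, because $q_c$ does not vanish on $c\cap P_p$.

Choose finitely many points $p_j$ such that the groups $P_{p_j}$ are standard for $S$ and include every $A_X$ with $X\subsetneq S$. Choose open balls about them whose triples satisfy Theorem \ref{space}(1) and whose translates cover $Y$. This is possible with arbitrarily small radii. A \emph{patch} $B$ is a $G$-translate of one of the pairs formed by the $j$th ball and the orbit $P_{p_j}S\subseteq M$. We treat $B$ as a ball. We write $P_B$ for the parabolic subgroup of its centre and $M_B$ for its set of markings. The group $P_B$ fixes $B$, and acts freely and transitively on $M_B$. We have:
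\begin{itemize}
\item the cover by patches has a positive Lebesgue number;
\item $B$ meets $Y_P$ if and only if $P\subseteq P_B$;
\item there are finitely many orbits of pairs of overlapping patches $B,B'$. If $B$ has the smaller radius, then $P_B\subseteq P_{B'}$, and $M_B$ lies within a fixed distance $D_0$ of $M_{B'}$.
\end{itemize}
The last point holds because the centre of $B$ lies in the triple of $B'$.

\begin{lem}\label{gate}
The nearest-point projection of $Y_P$ to $Y_Q$ lies in a bounded neighbourhood of $Y_P\cap Y_Q$ if this set is non-empty. Otherwise it has bounded diameter.
\end{lem}
\begin{proof}
Let two points of $Y_P$ have projections $a,a'$ which are far apart. By CAT$(-1)$ comparison, the geodesic between them passes within the Lebesgue number of a point of $[a,a']$ at bounded distance from $a$. So a patch near $a$ meets both $Y_P$ and $Y_Q$, and its centre lies in both. The two assertions follow; for the first, take $a'$ in the intersection.
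\end{proof}

{\it Proof of Theorem \ref{proj}.}
By induction, the theorem holds in every curve of $A$. Fix $c$ and let
$$T=\{(B,\mu)\ |\ c\subseteq P_B,\ \mu\in M_B\}.$$
We first define coordinates on each patch of $T$, then glue them, and finally retract $M$ onto $T$. Once the auxiliary choices are fixed, independently of $c$, every step is equivariant.

\emph{Step 1: local coordinates.} Let $P\supseteq c$ be a proper parabolic subgroup and $R$ its component containing $c$. Let $\mu\in M_P$ and $a\in P$. If $R\neq c$, put
$$\pi^P(\mu)=\pi_c(\mu|_R),\qquad t^P(\mu,a\mu)=t_c(\mu|_R,(a\mu)|_R).$$
If $R=c$, put $\pi^P(\mu)=y_{\mu|_c}$ and $t^P(\mu,a\mu)=q_c(a_c)$, where $a_c$ is the component of $a$ in $c$. For a patch we write $\pi^B,t^B$ for the restrictions of $\pi^{P_B},t^{P_B}$ to $M_B$.

Let $Q\subseteq P$ be standard for $\mu$. By the induction hypothesis and the properties of $Y(c)$ and $q_c$, the coordinates $\pi^P,t^P$ are bounded on $Q\mu$ if $c\not\subseteq Q$. If $c\subseteq Q$, they agree on $Q\mu$ with $\pi^Q,t^Q$ up to bounded error.

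Now suppose that $Q\subseteq P$ is not standard for $\mu$. Choose $\mu_1\in P\mu\cap M_Q$. By (a), replacing $a\mu$ by $a\mu_1$ causes an error which depends on $(P,Q,\mu)$ but \emph{not on $c$ or $a$}. Likewise, the coordinates $\pi^Q,t^Q$ on two given $Q$-orbits in $M_Q$ differ by an amount independent of $c$. Overlapping pairs form finitely many orbits and $M$ is locally finite, so we obtain:

\smallskip
$(*)$ Suppose that $B,B'$ overlap and meet $Y_c$, and that $\mu_i\in M_B$ is at bounded distance from $\mu'_i\in M_{B'}$ for $i=1,2$. Then $\pi^B(\mu_1)\approx\pi^{B'}(\mu'_1)$ and $t^B(\mu_1,\mu_2)\approx t^{B'}(\mu'_1,\mu'_2)$.
\smallskip

\emph{Step 2: gluing.} The maps $\pi^B$ already define a map $\pi$ on $T$. The $t^B$ only measure differences within one patch, and we must compare distant patches. Allow the following weighted \emph{steps} from $(B,\mu)$ to $(B',\mu')$:
\begin{itemize}
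\item[(i)] $B=B'$, with weight $t^B(\mu,\mu')$;
\item[(ii)] $B,B'$ overlap and $d_M(\mu,\mu')\leqslant D_0$, with weight $0$;
\item[(iii)] a curve $R$ with $c\subsetneq R\subseteq P_B\cap P_{B'}$ is standard for $\mu$ and $\mu'$, with weight $t_c(\mu|_R,\mu'|_R)$.
\end{itemize}
We claim that there is $K$ such that a closed chain of $k$ steps has total weight at most $Kk$ in absolute value.

Let $\mathcal G$ be the graph whose vertices are the patches meeting $Y_c$. It has an \emph{overlap edge} for each overlapping pair, and an \emph{$R$-edge} for each pair meeting $Y_R$, where $R\supsetneq c$ is a curve. Every edge is realized by a step. The overlap edges form a graph quasi-isometric to $Y_c$, and the $R$-edges cone off convex subsets. So $\mathcal G$ is hyperbolic.

Fix a marking at each vertex and a step over each edge. Completing this step by two steps of type (i) assigns a number to the edge, and hence an additive \emph{holonomy} to loops in $\mathcal G$. By $(*)$ and the induction hypothesis (b), the weight of a closed chain of $k$ steps is the holonomy of its image, up to $O(k)$. Hyperbolic graphs satisfy a linear isoperimetric inequality. It therefore suffices to bound the holonomy of loops of bounded length.

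The following loops have bounded holonomy.
\begin{itemize}
\item Triangles of overlap edges. Use a marking of the smallest patch, which is near markings of the other two.
\item Triangles of $R$-edges. Use one marking of $M_R$ in each patch and the quasi-cocycle property in $R$.
\item Bigons formed by an overlap edge and an $R$-edge. There are finitely many orbits of triples $(B,B',R)$, since a parabolic subgroup has finitely many conjugacy classes of parabolic subgroups. For each triple, the weights are bounded independently of $c$ by (a).
\item Bigons formed by an $R$-edge and an $R'$-edge. Passing through $R\vee R'$, we may assume that $R\subseteq R'$. Use markings in $M_R\cap M_{R'}$ and apply (b) in $R'$.
\end{itemize}
Realize a loop as the geodesic polygon through the centres of its patches; an $R$-edge then lies in $Y_R$. We may subdivide an $R$-edge at any patch meeting it. If the polygon has bounded perimeter, we replace its $R$-edges by paths of overlap edges. Coning it geodesically in $Y_c$ then fills it by boundedly many triangles of overlap edges. So its holonomy is bounded.

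In general, tree approximation cuts a polygon with boundedly many sides into boundedly many pieces. Each piece has bounded perimeter, or is a quadrilateral with two short sides and two long sides, lying in $Y_R$ and $Y_{R'}$, say. In the latter case, by Lemma \ref{gate}, both short sides are near patches meeting $Y_R\cap Y_{R'}$. Using these two patches, we decompose the quadrilateral into triangles of $R$-edges, triangles of $R'$-edges, one bigon, and two loops of bounded perimeter. This proves the claim.

We now use an idea of Neumann and Reeves \cite{NR}. For $u,u'\in T$, let $\varphi(u,u')$ be the infimum of $2K\cdot(\text{number of steps})-(\text{weight})$ over all chains from $u$ to $u'$. By the claim, $\varphi$ is finite; it is clearly subadditive. If a subchain of a nearly optimal chain has $k$ steps, and another chain with the same ends has $k'$ steps, then $k\leqslant3k'+1$. So nearly optimal chains are uniform quasi-geodesics in $\mathcal G$.

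Given $u_1,u_2,u_3$, the six nearly optimal chains between them all pass near one vertex of $\mathcal G$. Choose $u_0$ over this vertex. If $u$ lies over a nearby vertex, then $\varphi(u,u_0)+\varphi(u_0,u)$ is bounded, as one sees from a short chain and its reverse. Hence $\varphi(u_i,u_j)\approx\varphi(u_i,u_0)+\varphi(u_0,u_j)$ for $i\neq j$. It follows that
$$t(u,u')=\tfrac12\big(\varphi(u',u)-\varphi(u,u')\big)$$
is a quasi-cocycle on $T$. By the claim, it agrees up to bounded error with the weight of each step. Call a subset of $T$ \emph{small} if $\pi$ and $t$ are bounded on it.

\emph{Step 3: the retraction.} Choose paths $\gamma_j$ from $y_S$ to $p_j$, and paths from $y_S$ to $y_\mu$ for the neighbours $\mu$ of $S$, as in Theorem \ref{space}(2). Take $\varepsilon>0$ so small that:
\begin{itemize}
\item every ball of radius $3\varepsilon$ lies in a patch;
\item the paths to the neighbours stay at distance more than $\varepsilon$ from the singular points;
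\item if a point of $\gamma_j$ is within $\varepsilon$ of a singular point, its $2\varepsilon$-ball lies in the $j$th ball.
\end{itemize}
Then choose a second system of patches, called \emph{fine}, of diameter less than $\varepsilon$. Fix $D_1$ such that $M_b$ lies within $D_1$ of $M_B$ whenever a fine patch $b$ is contained in a patch $B$. We also require that each $\gamma_j$ be covered by fine patches $b$ with $d_M(S,M_b)\leqslant D_1$.

Let $\mathcal N$ be the closed $\varepsilon$-neighbourhood of $Y_c$, which is convex, and let $\partial\mathcal N$ be the set of points at distance exactly $\varepsilon$. For $y\in\partial\mathcal N$, let $T(y)$ be the set of $(B,\mu)\in T$ for which there is a fine patch $b$ with $y\in b\subseteq B$ and $d_M(\mu,M_b)\leqslant D_1$.

This set is non-empty, and it is small. Indeed, $b$ misses $Y_c$, so $c\not\subseteq P_b$. By Step 1, the pairs arising from given $b$ and $B$ form a small set. Two choices $b\subseteq B$ and $b'\subseteq B'$ are compared by applying $(*)$ and a step of type (ii) near a marking close to both $M_b$ and $M_{b'}$. Moreover, $T(y)$ meets $T(y')$ when $y,y'$ share a fine patch. So the union of the $T(y)$ along a path of bounded length in $\partial\mathcal N$ is small.

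For $\mu\in M$ let $r(\mu)=T(y)$, where $y$ is the point of $\mathcal N$ nearest to $y_\mu$. Put $\pi_c(\mu)=\pi(r(\mu))$. Let $t_c(\mu,\mu')$ be the mean of the supremum and the infimum of $t$ on $r(\mu)\times r(\mu')$.

Let $(B,\mu)\in T$. A translate of some $\gamma_j$ joins $y_\mu$ to the centre of $B$, and $(B,\mu)\in T(y)$ at the first point $y$ where it meets $\mathcal N$. Projection onto $\mathcal N$ does not increase lengths, so $r(\mu)\cup\{(B,\mu)\}$ is small. Taking patches with $P_B=R$ or $P_B=c$ proves (b) and (c).

Adjacent markings are joined by a path of bounded length outside $\mathcal N$. If $\mu\in M_Q$ and $c\not\subseteq Q$, all the points $y_{a\mu}$, $a\in Q$, are joined to one point by translates of a path $\gamma_j$, and these avoid $\mathcal N$. This proves the first two cases of (a).

Finally, let $d$ cross $c$. Let $J=Y_c\cap Y_d$ if this is non-empty; otherwise let $J$ be one point of the projection of $Y_c$ to $Y_d$. By Lemma \ref{gate}, every $y\in Y_d$ satisfies $d_Y(y,Y_c)\geqslant d_Y(y,J)-K'$ for a constant $K'$. Given $\mu\in M_d$, go from $y_\mu$ to $Y_d$ along a translate of some $\gamma_j$. Continue along the shortest geodesic to $J$, and stop if $\mathcal N$ is reached. At distance $l$ from $\mathcal N$, projection onto $\mathcal N$ divides lengths by at least $\cosh l$. So the projected path has bounded length.

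If $Y_c\cap Y_d=\emptyset$, then $Y_d$ misses $\mathcal N$. All these paths have the same endpoint, and we are done. Otherwise $R=c\vee d$ is a curve, and the path ends at a point $y\in Y_d\cap\partial\mathcal N$. Take $(B,\nu)\in T(y)$, with fine patch $b$. Then $d\subseteq P_b$ and $R\subseteq P_B$. Move $\nu$ in $M_B$ by a bounded amount to make $P_b$ standard, then by an element of $P_b$ to make $d$ standard. Next replace it by a marking in $M_B\cap M_d\cap M_R$. By the induction hypothesis (a), these moves change the coordinates by bounded amounts. Any two pairs so obtained are joined by a step of type (iii). By (a) applied in $R$, they form a small set.\hfill$\Box$

\subsection{The hierarchical structure}
Every multicurve is standard for some marking. Indeed, its maximal elements commute and each has a fixed point in $Y$, so they have a common fixed point $p$. One then argues by induction in the components of $P_p$. It follows that there are finitely many orbits of multicurves, and that maximal multicurves have $n-1$ elements. Since standard multicurves form a sphere, it also follows that \emph{no curve of a link is compatible with the whole link}.

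Let $\sigma$ be a multicurve. For $R\in\sigma\cup\{A\}$, let $Q_R$ be the parabolic subgroup generated by the curves of $\sigma$ strictly contained in $R$. By Theorem \ref{facts}(2), $\Lk\sigma$ is the join of the domains $U(Q_R,R)$, taken over those $R$ in which $Q_R$ has corank at least two. We put $\sigma^\perp=\sigma\cup\Lk\sigma$.

A curve $d$ \emph{cuts} $U=U(Q,R)$ if it crosses $R$, or if $d\subsetneq R$ and $d\not\subseteq Q$. If $d$ does not cut $U$, then $d$, $R$ and the components of $Q$ form a multicurve (omitting $R$ if $R=A$). Filling its other domains, we see that $d$ belongs to a multicurve with link $U$. We set $\pi_A(\mu)=y_\mu$.

\begin{lem}\label{cut}
Suppose that $d$ cuts $U=U(Q,R)$, and let $J$ be the projection of $\pi_R(M_d)$ to $Y(R)_Q$.
\begin{itemize}
\item[(1)] If $d\vee Q\subsetneq R$, then $J$ lies in a bounded neighbourhood of $Y(R)_{d\vee Q}$. Otherwise $J$ has bounded diameter.
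\item[(2)] Some curve of $U$ is compatible with all the curves of $U$ which are compatible with $d$.
\end{itemize}
\end{lem}
\begin{proof}
If $d$ crosses $R$, (1) follows from Theorem \ref{proj}(a). If $d\subsetneq R$ and $\mu\in M_d$, the $d$-orbit of $\pi_R(\mu)$ is bounded. So $\pi_R(\mu)$ is near $Y(R)_d$, and Lemma \ref{gate} applies.

For (2), consider the curves $c\in U$ compatible with $d$; we may assume that there is one. Their twists normalize $d$, $Q$ and $R$. In the first case of (1), they normalize $Q'=d\vee Q$. In the second case they fix the circumcentre $p$ of $J$, so these curves lie in $Q'=P_p$. In both cases $Q\subsetneq Q'\subsetneq R$. A component of $Q'$ not contained in $Q$ belongs to $U$ and is normalized by a power of each $z_c$. By Theorem \ref{facts}(2), it is the required curve.
\end{proof}

\begin{lem}\label{wedge}
For any multicurves $\sigma,\tau$ there is a multicurve $\sigma'\supseteq\sigma$ such that $\Lk\sigma'\subseteq\Lk\tau$ and $\sigma^\perp\cap\tau^\perp\subseteq\sigma'^\perp$. Every link contained in $\sigma^\perp\cap\tau^\perp$ is contained in $\Lk\sigma'$.
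\end{lem}
\begin{proof}
Take $\sigma'\supseteq\sigma$ maximal subject to $\sigma^\perp\cap\tau^\perp\subseteq\sigma'^\perp$. If some $d\in\tau$ cut a domain of $\Lk\sigma'$, we could add to $\sigma'$ the curve given by Lemma \ref{cut}(2). So no curve of $\tau$ cuts these domains, and $\Lk\sigma'\subseteq\Lk\tau$. A link contained in $\sigma'^\perp$ cannot contain a curve of $\sigma'$, since that curve would be compatible with the whole link.
\end{proof}

\begin{lem}\label{flip}
If a flip pair $c,c'$ lies in $\Lk\sigma$, it lies in $\Lk\tau$ for some $\tau\supseteq\sigma$ with $n-2$ elements. There are finitely many orbits of such triples $(\tau,c,c')$.
\end{lem}
\begin{proof}
Choose $\tau_0$ with $n-2$ elements and $c,c'\in\Lk\tau_0$. This link has no edges, and is a domain $U=U(Q,R)$. Lemma \ref{wedge} gives $\tau\supseteq\sigma$ with $c,c'\in\Lk\tau\subseteq U$, so $\tau$ has $n-2$ elements. By symmetry, all multicurves with $n-2$ elements whose link contains $c,c'$ have link $U$.

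By Lemma \ref{cut}(2), no curve of such a multicurve cuts $U$. So each of its curves lies in $Q$, contains $R$, or commutes with $R$. The group $Q$ has finitely many orbits on multicurves inside $Q$, and fixes curves of the other two kinds. The centralizer of $R$ has finitely many orbits on multicurves of the other two kinds, because its product with $R$ has finite index in the normalizer of $R$. Both groups fix $c$ and $c'$. Finally, there are finitely many orbits of flip pairs.
\end{proof}

\begin{lem}\label{hyp}
The graph $\mathcal C(U)$ is connected and hyperbolic. There is a map $\pi_U$ from $M$ to $\mathcal C(U)$ such that $\pi_U(M_d)$ is bounded if $d$ cuts $U$, and lies near $d$ if $d\in U$.
\end{lem}
\begin{proof}
Let $U=U(Q,R)$, and consider markings of $R$ for which $Q$ is standard. Every curve of $U$ is standard for one of them. For a given marking, the standard curves of $U$ span a sphere, which is connected or is a flip pair. A move of Theorem \ref{facts}(3) keeps standard some parabolic subgroup containing $Q$ with corank one, and hence some curve of $U$. So $\mathcal C(U)$ is connected. By Lemma \ref{flip}, the stabilizer $H$ of $(Q,R)$ in $G$ has finitely many orbits of edges in $\mathcal C(U)$.

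Form the overlap graph of the patches of $Y(R)$ meeting $Y(R)_Q$. For each $c\in U$, add a vertex $c$ joined to the patches meeting $Y(R)_{c\vee Q}$. The resulting graph $\mathcal H$ is hyperbolic, and $H$ has finitely many orbits of edges in it. The stabilizer of a patch $B$ has bounded orbits in $\mathcal C(U)$. Indeed, if $P_B\neq Q$, it permutes the components of $P_B$ not contained in $Q$. If $P_B=Q$, it acts through a finite group, since $Q$ fixes every curve of $U$.

The identity of $U$ therefore extends to equivariant coarse maps between $\mathcal H$ and $\mathcal C(U)$ in both directions. They are coarsely Lipschitz and coarsely inverse, so $\mathcal C(U)$ is hyperbolic. Define $\pi_U$ by composing $\pi_R$ with the projection to $Y(R)_Q$ and the resulting map to $\mathcal C(U)$. The last assertion follows from Lemma \ref{cut}(1), since $d\vee Q$ contains a curve of $U$ whenever $Q\subsetneq d\vee Q\subsetneq R$.
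\end{proof}

\begin{lem}\label{qi}
For $D$ large, $\mathcal W$ is connected and equivariantly quasi-isometric to $M$.
\end{lem}
\begin{proof}
For a maximal multicurve $\sigma$, let $M_\sigma=\bigcap_{c\in\sigma}M_c$. This is a finite union of orbits of the group generated by the twists of $\sigma$. Indeed, $Q_A$ has corank one, so $M_{Q_A}$ is a single $Q_A$-orbit by Theorem \ref{facts}(3). Now use induction in the components of $Q_A$, in each of which the stabilizer of a marking is generated by the Garside element. By Theorem \ref{proj}, for $\nu\in M_\sigma$ and $c\in\sigma$,
$$t_c\Big(\nu,\prod_{d\in\sigma}z_d^{k_d}\,\nu\Big)\approx k_c.$$
Here we use (c) for $d=c$, (b) for $d\supsetneq c$, and (a) otherwise. Hence each vertex $(\sigma,(\mu_c))$ of $\mathcal W$ has a \emph{realization}: a marking $\nu\in M_\sigma$ with $t_c(\nu,\mu_c)\approx0$ for all $c\in\sigma$. It is unique up to bounded distance.

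The ends of a twist edge have nearby realizations. Consider a flip edge from $\tau\cup\{c\}$ to $\tau\cup\{c'\}$, with label $\mu\in M_c\cap M_{c'}$. By Lemma \ref{flip} there are $\nu\in M_{\tau\cup\{c\}}$ and $\nu'\in M_{\tau\cup\{c'\}}$ at bounded distance. Twisting both along $\tau$, we may assume that they realize the labels on $\tau$. Since $\nu',\mu\in M_{c'}$, we have $t_c(\nu,\mu)\approx t_c(\nu',\mu)\approx0$. Similarly $t_{c'}(\nu',\mu)\approx0$. So realization is coarsely Lipschitz.

Conversely, send $\mu\in M$ to a standard maximal multicurve with all labels equal to $\mu$. Any two choices are related by boundedly many flips. For $s\in\mu$, a standard maximal multicurve containing $\langle s\rangle$ is also standard for $s\mu$. So the images of adjacent markings are at bounded distance if $D$ is large. The two maps are coarsely inverse and coarsely equivariant.
\end{proof}

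{\it Proof of Theorem \ref{main}.}
Let $\Sigma$ be a simplex of $\mathcal X$ lying over the multicurve $\sigma$. Its link is the join of the following pieces:
\begin{itemize}
\item the preimage of each domain of $\Lk\sigma$;
\item the set $L_c$ of leaves over $c$, for each $c\in\sigma$ over which $\Sigma$ has only the apex;
\item the apex $c$, for each $c\in\sigma$ over which $\Sigma$ has only a leaf.
\end{itemize}
In particular there are finitely many orbits of links. We check the conditions of Theorem \ref{criterion}.

(C1) If $\Lk\tau\subsetneq\Lk\sigma$, Lemma \ref{wedge} gives $\sigma'\supsetneq\sigma$ with $\Lk\sigma'=\Lk\tau$. So $\Lk\tau$ has smaller dimension than $\Lk\sigma$. Along a chain of links in $\mathcal X$, the set $\Lk\sigma$ thus changes at most $n$ times. There are at most $n$ pieces of the other two kinds.

(C2) A point or a non-trivial join has diameter at most two, so two cases remain. Note that if two vertices over $d$ and $d'$ are adjacent in $\mathcal X^+$, then $M_d\cap M_{d'}\neq\emptyset$.

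Suppose that $\Lk\Sigma$ is the preimage of a domain $U$. Then $\Lk^+\Sigma$ is quasi-isometric to $\mathcal C(U)$, and every vertex of $\mathcal X_\Sigma^+$ lies over a curve $d$ cutting $U$. By Lemma \ref{hyp}, sending this vertex to $\pi_U(M_d)$ is a coarsely Lipschitz retraction onto a hyperbolic graph.

Suppose that $\Lk\Sigma=L_c$. Fix $\mu_0\in M_c$ and put $f=t_c(\mu_0,\cdot)$. This function is coarsely surjective onto $\mathbb R$ by Theorem \ref{proj}(c). So for large $D$ it gives a quasi-isometry from $\Lk^+\Sigma$ to $\mathbb R$. Every other vertex of $\mathcal X^+_\Sigma$ lies over a curve $d$ crossing $c$; send it to the bounded set $f(M_d)$. If it is adjacent to $(c,\mu)$, then $\mu\in M_d$. So the extended map is coarsely Lipschitz, and $\Lk^+\Sigma$ is quasi-isometrically embedded.

(C3) Let $\Sigma_1,\Sigma_2$ lie over $\sigma,\tau$, and take $\sigma'$ from Lemma \ref{wedge}. Extend $\Sigma_1$ to a simplex $\Sigma'$ over $\sigma'$ as follows. Over $c\in\sigma'$, take the apex alone if $L_c\subseteq\Lk\Sigma_1\cap\Lk\Sigma_2$, and an edge otherwise. Then $\Lk\Sigma'\subseteq\Lk\Sigma_2$. A link of large diameter in $\Lk\Sigma_1\cap\Lk\Sigma_2$ is either some $L_c$ with $c\in\sigma'^\perp$, or the preimage of a domain contained in $\Lk\sigma'$. In both cases it lies in $\Lk\Sigma'$.

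(C4) For a twist edge, the two vertices are leaves over the same curve. Extend $\Sigma$ and one of them to a maximal simplex, then exchange the leaves. For a flip edge, they lie over a flip pair in $\Lk\sigma$. Extend $\Sigma$ over the multicurve $\tau$ of Lemma \ref{flip}, and perform the same flip.

By Theorem \ref{criterion} and Lemma \ref{qi}, $A/Z(A)$ is hierarchically hyperbolic, with the stated hyperbolic spaces. Let $A$ act on $\mathbb R$ by translations, through the exponent sum. Its action on $\mathcal W\times\mathbb R$ is metrically proper and cobounded, and preserves the product structure of \cite[Section 8]{BHS2}. So $A$ is hierarchically hyperbolic. The same holds for $\mathbb Z$ and for direct products \cite{BHS2}, which covers the remaining groups of spherical type.\hfill$\Box$

\medskip
{\it Proof of Corollary \ref{cor}.}
Part (1) is the distance formula of \cite{BHS2}. For $n\geqslant3$ the sphere of standard multicurves is connected, so the curves of a flip pair are at bounded distance in the graph of \cite{CGGW}. That graph is therefore quasi-isometric to the top-level space $\mathcal X^+$, on which the action is acylindrical by \cite{BHS1}. This gives (2).

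Loxodromic elements of an acylindrical action are Morse \cite{Sisto}. Conjugate infinite-order Morse elements of a hierarchically hyperbolic group have linearly bounded conjugators \cite{AB}. As $x$ and $y$ have the same exponent sum, any lift to $A$ of a conjugator in $A/Z(A)$ conjugates $x$ to $y$. This gives (3).

Choosing a leaf in each of several pairwise orthogonal unbounded links yields distinct compatible curves. So the rank of the structure is at most $n-1$, and the lines of a maximal multicurve attain this value. Part (4) then follows from \cite{BHS3}.\hfill$\Box$

\medskip
Corollary \ref{cor}(3) is the input from surface theory in the bound on cyclic slidings of \cite{Calvez}. The other input, from \cite{GGM}, holds in every Garside group. That argument therefore applies to all irreducible spherical types of rank at least three: a loxodromic super summit element $x$ with a rigid conjugate becomes rigid after $O(|x|)$ cyclic slidings.

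We have not addressed the following problems:
\begin{itemize}
\item[(i)] make the constants of Theorem \ref{proj} explicit;
\item[(ii)] read $\pi_c$ and $t_c$ off the Garside normal form;
\item[(iii)] decide whether $\mathcal X^+$ is quasi-isometric to the additional length graph, as conjectured in \cite{CW3}.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AB} C. Abbott, J. Behrstock, \textit{Conjugator lengths in hierarchically hyperbolic groups}, Groups Geom. Dyn. 17 (2023).
\bibitem{AKP} S. Alexander, V. Kapovitch, A. Petrunin, \textit{Alexandrov geometry: foundations}, Grad. Stud. Math. 236, Amer. Math. Soc., 2024; arXiv:1903.08539.
\bibitem{Allcock} D. Allcock, \textit{Completions, branched covers, Artin groups and singularity theory}, Duke Math. J. 162 (2013).
\bibitem{BHMS} J. Behrstock, M. Hagen, A. Martin, A. Sisto, \textit{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, J. Topol. 17 (2024).
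\bibitem{BHS1} J. Behrstock, M. Hagen, A. Sisto, \textit{Hierarchically hyperbolic spaces I: curve complexes for cubical groups}, Geom. Topol. 21 (2017).
\bibitem{BHS2} J. Behrstock, M. Hagen, A. Sisto, \textit{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. 299 (2019).
\bibitem{BHS3} J. Behrstock, M. Hagen, A. Sisto, \textit{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).
\bibitem{dBP} M. de Borbon, D. Panov, \textit{Polyhedral K\"ahler cone metrics on $\mathbb C^n$ singular at hyperplane arrangements}, arXiv:2106.13224.
\bibitem{Bowditch} B. Bowditch, \textit{Notes on locally CAT(1) spaces}, in Geometric group theory (Columbus, 1992), de Gruyter, 1995.
\bibitem{BH} M. Bridson, A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{BS} E. Brieskorn, K. Saito, \textit{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. 17 (1972).
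\bibitem{Calvez} M. Calvez, \textit{Fast Nielsen-Thurston classification of braids}, Algebr. Geom. Topol. 14 (2014).
\bibitem{CW1} M. Calvez, B. Wiest, \textit{Curve graphs and Garside groups}, Geom. Dedicata 188 (2017).
\bibitem{CW2} M. Calvez, B. Wiest, \textit{Acylindrical hyperbolicity and Artin-Tits groups of spherical type}, Geom. Dedicata 191 (2017).
\bibitem{CW3} M. Calvez, B. Wiest, \textit{Hyperbolic structures for Artin-Tits groups of spherical type}, arXiv:1904.02234.
\bibitem{CD} M. Carr, S. Devadoss, \textit{Coxeter complexes and graph-associahedra}, Topology Appl. 153 (2006).
\bibitem{CHL} W. Couwenberg, G. Heckman, E. Looijenga, \textit{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101 (2005).
\bibitem{CGGW} M. Cumplido, V. Gebhardt, J. Gonz\'alez-Meneses, B. Wiest, \textit{On parabolic subgroups of Artin-Tits groups of spherical type}, Adv. Math. 352 (2019).
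\bibitem{GGM} V. Gebhardt, J. Gonz\'alez-Meneses, \textit{The cyclic sliding operation in Garside groups}, Math. Z. 265 (2010).
\bibitem{Godelle} E. Godelle, \textit{Normalisateur et groupe d'Artin de type sph\'erique}, J. Algebra 269 (2003).
\bibitem{HMS} M. Hagen, A. Martin, A. Sisto, \textit{Extra-large type Artin groups are hierarchically hyperbolic}, Math. Ann. 388 (2024).
\bibitem{KR} I. Kapovich, K. Rafi, \textit{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. 8 (2014).
\bibitem{MM1} H. Masur, Y. Minsky, \textit{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).
\bibitem{MM2} H. Masur, Y. Minsky, \textit{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).
\bibitem{NR} W. Neumann, L. Reeves, \textit{Central extensions of word hyperbolic groups}, Ann. of Math. 145 (1997).
\bibitem{PP} D. Panov, A. Petrunin, \textit{Ramification conjecture and Hirzebruch's property of line arrangements}, Compos. Math. 152 (2016).
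\bibitem{Paris} L. Paris, \textit{Parabolic subgroups of Artin groups}, J. Algebra 196 (1997).
\bibitem{Sisto} A. Sisto, \textit{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).
\bibitem{Wajnryb} B. Wajnryb, \textit{Artin groups and geometric monodromy}, Invent. Math. 138 (1999).
\end{thebibliography}
\end{document}
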